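\documentclass[10pt,reqno]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}\newcommand{\sH}{\mathsf H}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\op}{\mathrm{op}}

\title{Asymptotic Expansion of Spherical Integrals of Arbitrary Rank up to the Critical Coupling}
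\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove a full asymptotic expansion in $1/N$ for the orthogonal and unitary spherical integrals of two matrices of arbitrary rank, and for their analogues at every $\beta>0$. It holds for all couplings below the first singularity of the leading term, which we identify as the blow-up time of a Liouville equation. For a large class of spectral distributions, including the uniform and semicircle laws, there is no singularity and the expansion holds at every coupling. In finite rank it holds in the whole subcritical range.
\end{abstract}
\maketitle

\section{Introduction}
The object of this paper is the spherical integral
\begin{align}\label{int}
I_N=I_N^{(\beta)}(t;A_N,B_N)=\int\exp\Big\{\frac{\beta}{2}Nt\,\mathrm{Tr}(A_NU^*B_NU)\Big\}dm_N^{(\beta)}(U),\qquad t\ge0.
\end{align}
Here $m_N^{(1)}$ and $m_N^{(2)}$ are the Haar probability measures of $O(N)$ and $U(N)$. For other $\beta>0$, $I_N$ is the multivariate Bessel function recalled in Section \ref{sec2}. The eigenvalues $a_i$ of $A_N$ and $b_i$ of $B_N$ lie in fixed intervals $J=[a_-,a_+]$ and $J'=[b_-,b_+]$, and $\mu_N,\nu_N$ are their empirical distributions. Nothing is assumed on the ranks.

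Let $\mu,\nu$ be probability measures on $J,J'$. We call a smooth function $\rho>0$ on $J\times J'$ a \emph{Liouville density} for $(t,\mu,\nu)$ if
\begin{align}\label{liou}
\partial_x\partial_y\log\rho=2t\rho,\qquad \int\rho(x,\cdot)\,d\nu=\int\rho(\cdot,y)\,d\mu=1\quad\text{for all }x\in J,\ y\in J'.
\end{align}
For $t=0$ the only one is $\rho=1$. Let $t_c(\mu,\nu)$ be the supremum of those $t_1$ for which there is a continuous family $(\rho_t)_{0\le t\le t_1}$ of Liouville densities. Measures carry the weak topology, and analyticity in a measure is defined in Section \ref{sec2}. We prove the following.

\begin{theorem*}
Let $\beta>0$. We have $t_c>0$, the set $\cO=\{(t,\mu,\nu):0\le t<t_c(\mu,\nu)\}$ is open, and there are analytic functions $F_0,F_1,\dots$ on $\cO$ with the following properties.
\begin{enumerate}
\item[(i)] For every $n$, uniformly while $(t,\mu_N,\nu_N)$ stays in a compact subset of $\cO$,
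\begin{align}\label{main}
\frac{2}{\beta N^2}\log I_N^{(\beta)}(t;A_N,B_N)=\sum_{k=0}^n\frac{F_k(t,\mu_N,\nu_N)}{N^k}+O\Big(\frac1{N^{n+1}}\Big).
\end{align}
\item[(ii)] The leading term is $F_0=\int_0^te(s,\mu,\nu)\,ds/s$, where
\begin{align*}
e(t,\mu,\nu)=t\iint xy\,\rho_t\,d\mu\,d\nu+\frac12\iint\Big(\int\sqrt{\rho_t(x,y)\rho_t(x',y)}\,\nu(dy)\Big)^2\mu(dx)\mu(dx')-\frac12.
\end{align*}
\item[(iii)] The range is sharp: if $t_c<\infty$, the second derivative of $F_0$ in $(\mu,\nu)$ blows up as $t\uparrow t_c$.
\item[(iv)] We have $t_c=\infty$ if $\nu\ge c\,dy$ on $J'$ for some $c>0$, whatever $\mu$ is. We also have $t_c=\infty$ if $\mu\ge f\,dx$ and $\nu\ge g\,dy$, where $f,g\ge0$ and $1/f\in L^1(J)$, $1/g\in L^1(J')$.
\end{enumerate}
\end{theorem*}

In particular \eqref{main} holds for all $t<t_c(\mu,\nu)$ as soon as $\mu_N\to\mu$ and $\nu_N\to\nu$, at any speed. By (iv) it holds for \emph{every} $t$ if $\mu,\nu$ have continuous densities which are positive inside $J,J'$ and vanish at most like a square root at the endpoints. We prove no expansion for $t\ge t_c$.

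For $A_N$ of rank one, Guionnet and Ma\"{\i}da \cite{GuMa} found the limit and its phase transition. The limit was extended to rank $o(N)$ by Husson and Ko \cite{HuKo}. Huang \cite{Hu} proved a full expansion in rank one, for $\beta=1,2$ and $|\theta|<1/(4M^2+10M+1)$, where $\theta$ is the nonzero eigenvalue of $\frac\beta2tA_N$ and $\|B_N\|<M$. Corollary \ref{cor1} extends it up to the transition of \cite{GuMa}, and to ranks up to a small multiple of $N$.

In full rank, the limit of \eqref{main} was derived by Matytsin \cite{Ma} and established by Guionnet and Zeitouni \cite{GuZe}; see \cite{HuMc} for generalized Bessel functions and \cite{MaMo} for a recent account. The corrections were obtained for $\beta=2$ and small $t$ by Guionnet and Novak \cite{GuNo}, who present their theorem as the perturbative version of an expansion conjectured by Matytsin. Novak \cite{No} treated $\beta=2$ and small complex $t$. To our knowledge, no full-rank expansion for general spectra was known beyond small coupling, for any $\beta$.

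Our proof does not use the Schwinger--Dyson equations or the character expansions of these works. We write $I_N$ as the $\ell^1$ norm of a positive function on the symmetric group, which solves a Feynman--Kac equation for random transpositions. The ground state of this equation is a mean field problem, and we show that $\rho_t$ solves it. This yields an approximation in $\ell^2$. The $\ell^1$ norm is carried by permutations which are negligible in $\ell^2$, and we reach them along a Hamiltonian trajectory, which a conservation law shows to be unique and nondegenerate.

Several ingredients come from elsewhere. The differential system for the Dunkl kernel along a ray was used at fixed $N$ in \cite{RoJe}. The commuting operators of Section \ref{sec3} are those of Gaudin \cite{Ga}, and our Lax matrix is of the type studied in \cite{AHH}. With uniform marginals, \eqref{liou} is Starr's equation for Mallows permutations \cite{St}. The pair of functions in Appendix \ref{appA} is related to the dispersionless Toda description of \eqref{int} in \cite{Zi} and to conformal welding \cite{Te}. Section \ref{sec4} follows the WKB construction at the bottom of a well \cite{HeSj}, and Section \ref{sec5} adapts semiconcavity arguments from optimal control \cite{CaSi}.

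\textbf{Organization of the Paper.} Section \ref{sec2} sets up the notation. Section \ref{sec3} solves the mean field problem, and Section \ref{sec4} gives the approximation in $\ell^2$. Parts (i) and (ii) are proved in Section \ref{sec5}. Section \ref{sec6} contains (iii), (iv), the low rank case and the unitary case. Three technical lemmas are proved in the Appendix.

\section{Some Notations}\label{sec2}
We write $\alpha=\beta/2$, $\cR=J\times J'$, $z=(x,y)$ and $z'=(x',y')$. The constants $c,C>0$ may change from line to line.

\subsection{The Symmetric Group}
The Dunkl kernel $E(u,v)$ is the entire function on $\mathbb C^N\times\mathbb C^N$ with $E(0,v)=1$ and
\begin{align*}
\partial_{u_i}E(u,v)+\alpha\sum_{j\ne i}\frac{E(u,v)-E((ij)u,v)}{u_i-u_j}=v_iE(u,v).
\end{align*}
It is invariant under simultaneous permutations of $u$ and $v$ \cite{Op}. Its average over the permutations of $v$ is the multivariate Bessel function, which for $\beta=1,2$ equals $\int e^{\mathrm{Tr}(uU^*vU)}dm_N^{(\beta)}$ \cite{Je}.

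For functions on $\mathfrak S_N$ let $(f,g)=\frac1{N!}\sum_\sigma f(\sigma)g(\sigma)$, $\|f\|_2^2=(f,f)$ and $s_{ij}f(\sigma)=f(\sigma\circ(ij))$. Put
\begin{align*}
E_t(\sigma)=E\big(\alpha Nta,(b_{\sigma(i)})_i\big),\qquad\pi_\sigma=\frac1N\sum_i\delta_{(a_i,b_{\sigma(i)})}.
\end{align*}
Then $I_N=(1,E_t)$. Multiplying the $i$-th equation by $u_i$ and summing, we get
\begin{align}\label{FK}
\frac t{\alpha N}\partial_tE_t=\sH_tE_t,\qquad E_0=1,\qquad\sH_t=t\sum_ia_ib_{\sigma(i)}+\frac1N\sum_{i<j}(s_{ij}-1).
\end{align}
The matrix $\sH_t$ is symmetric with nonnegative off-diagonal entries, so \eqref{FK} obeys the maximum principle. Thus $E_t>0$, $|\log E_t|\le CN^2t$, and
\begin{align}\label{der}
\frac1{\alpha N^2}\partial_t\log I_N=\frac{(E_t,\int xy\,d\pi_\sigma)}{(E_t,1)}.
\end{align}
For any such matrix $\sH$ and any $u>0$ we have
\begin{align}\label{barta}
(gu,\sH gu)=(g^2u,\sH u)-\frac1{2N!}\sum_{\sigma,\sigma'}\sH(\sigma,\sigma')u(\sigma)u(\sigma')(g(\sigma)-g(\sigma'))^2.
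\end{align}
Hence, as a quadratic form, $\sH$ is at most the multiplication by $\sH u/u$.

\subsection{Functions of a Measure}
For an integer $m\ge2$, let $\cX=\cX_m$ be the Hilbert tensor product of the Sobolev spaces $H^m(J)$ and $H^m(J')$. It is a Banach algebra, compactly embedded in $C^1(\cR)$. The probability measures on $\cR$ form a compact subset $\cP$ of $\cX^*$, on which the norm $\|\cdot\|$ induces the weak topology. Let $\cG\subset\cX$ be the space of functions $f(x)+g(y)$, and $\cV=\cX/\cG$. Then $\cV^*$ consists of the functionals with zero marginals.

We always work on the hyperplane of total mass one, so gradients are defined up to an irrelevant constant. A function $\Theta(\pi)$ is viewed as a function on $\mathfrak S_N$ through $\pi_\sigma$. In the Theorem, \emph{analytic} means that for every $m\ge2$ the function is locally the restriction of a real analytic function on $\mathbb R\times H^m(J)^*\times H^m(J')^*$.

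Define $\Delta\phi(z,z')=\phi(x,y')+\phi(x',y)-\phi(z)-\phi(z')$ and
\begin{align*}
\cH(\pi,\phi)=t\la\pi,xy\ra+\tfrac12\la\pi\otimes\pi,e^{\Delta\phi}-1\ra.
\end{align*}
This function is analytic on $\cX^*\times\cX$ and depends on $\phi$ only modulo $\cG$. For smooth $\Theta$, Taylor's formula gives
\begin{align}\label{symbol}
\sH_te^{N\Theta}=\big(N\cH(\pi,\nabla\Theta)+O(1)\big)e^{N\Theta}.
\end{align}
The corresponding Hamilton equations are $\dot\pi=\partial_\phi\cH$, $\dot\phi=-\partial_\pi\cH$, that is,
\begin{align}\label{ham}
\la\dot\pi_s,u\ra=\tfrac12\la\pi_s\otimes\pi_s,e^{\Delta\phi_s}\Delta u\ra,\qquad-\dot\phi_s(z)=txy+\int(e^{\Delta\phi_s(z,z')}-1)\pi_s(dz').
\end{align}
The first is a Boltzmann equation with bounded rates. It conserves the marginals. As $s$ increases it preserves $\cP$, and also the property of having a density bounded above and below with respect to the product of the marginals.

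\begin{remark}\label{loss}
The map $z\mapsto\delta_z\in\cX_m^*$ is of class $C^{m-1}$, and $C^{m-1}(\cR^2)\subset\cX_{m'}\otimes\cX_{m'}$ if $4m'<m$. So if $\Theta$ is analytic on an open set of $\cX_m^*$, then $N^{-1}e^{-N\Theta}\sH_te^{N\Theta}$ is an analytic function of $(\pi,1/N)\in\cX_{m'}^*\times\mathbb R$. Each order in our expansions lowers $m$ in this way. We fix the order first and then take $m$ large enough. All the lemmas hold for every $m\ge2$.
\end{remark}

Let $\cD(\pi)$ be the relative entropy of $\pi$ with respect to $\mu\otimes\nu$ if $\pi$ is a coupling of $\mu$ and $\nu$, and $+\infty$ otherwise. We use two known facts. First, if $\mu_N\to\mu$, $\nu_N\to\nu$ and $\sigma$ is uniform, then $\pi_\sigma$ satisfies a large deviation principle with speed $N$ and rate $\cD$. This is the theorem of \cite{Tr,Mu} for uniform marginals, pushed forward by the quantile functions. Thus
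\begin{align}\label{ldp}
\tfrac1N\log(1,e^{N\Theta})\to\max(\Theta-\cD)\qquad\text{for continuous }\Theta.
\end{align}
Second, for $\phi\in\cX$ the unique maximizer of $\la\pi,\phi\ra-\cD(\pi)$ is \cite{BLN}
\begin{align}\label{sink}
e^{\phi+f(x)+g(y)}\mu\otimes\nu,\qquad e^{-f}=\int e^{\phi+g}d\nu,\quad e^{-g}=\int e^{\phi+f}d\mu.
\end{align}
These formulas define $f,g$ on all of $J,J'$, and $f+g\in\cG$.

\subsection{Liouville Densities}
The following is proved in Appendix \ref{appA}.
\begin{lemma}\label{lem1}
(a) Given a base point $(x_0,y_0)\in\cR$, every Liouville density has the form
\begin{align}\label{pq}
\rho=\frac{p'(x)q'(y)}{(1-tp(x)q(y))^2},\qquad p(x_0)=q(y_0)=0,\quad p'(x_0)=1,\quad tpq<1.
\end{align}
The marginal conditions say that $p$ and $q$ are the inverse functions of
\begin{align}\label{XX}
X(\zeta)=x_0+\int\frac{\zeta q'\,d\nu}{1-t\zeta q},\qquad\tilde X(\zeta)=y_0+\int\frac{\zeta p'\,d\mu}{1-t\zeta p}.
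\end{align}
(b) A Liouville density continues to nearby $(t,\mu,\nu)$, locally uniquely, as an analytic function with values in $\cX$. Hence $t_c>0$, $\cO$ is open, and $\rho_t$ is well defined and analytic on $\cO$.

(c) If $t_c<\infty$, then $\iint_\cR\rho_t\,dx\,dy\to\infty$ as $t\uparrow t_c$.
\end{lemma}
By (a), the $\rho_t$ with $t\le t_1<t_c$ extend to a slightly larger rectangle. After enlarging $J,J'$, we may therefore assume in Sections \ref{sec3}--\ref{sec5} that the marginals are supported at a fixed distance from the endpoints.

We put $\pi^*=\rho\,\mu\otimes\nu$, $\phi^*=\frac12\log\rho$ and $r=e^{\Delta\phi^*}$. By \eqref{pq},
\begin{align*}
r=1-t\,\frac{p(x)-p(x')}{1-tp(x)q(y')}\cdot\frac{q(y)-q(y')}{1-tp(x')q(y)},\qquad\partial_x\partial_yr=-t\,\frac{\rho(x,y')\rho(x',y)}{\rho(z')}.
\end{align*}
So $txy+\int r\,\pi^*(dz')\in\cG$. Moreover the exchange of $y$ and $y'$ preserves $r\,\pi^*\otimes\pi^*$ and changes the sign of $\Delta u$. Hence $(\pi^*,\phi^*)$ is an equilibrium of \eqref{ham} modulo $\cG$. Its energy is $\cH(\pi^*,\phi^*)=e$.

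\section{First Order Problem}\label{sec3}
For a coupling $\pi=\psi^2\mu\otimes\nu$ with $\psi\ge0$ bounded, define
\begin{align*}
\cE(\pi)=t\la\pi,xy\ra+\frac12\iint\Big(\int\psi(x,y)\psi(x',y)\nu(dy)\Big)^2\mu(dx)\mu(dx')-\frac12.
\end{align*}
If $\log\psi\in\cX$, this is $\cH(\pi,\log\psi)$. Let $\|\eta\|_\op$ be the supremum of $\la\eta,v\otimes w\ra$ over $\|v\|_{H^2},\|w\|_{H^2}\le1$. The reproducing kernel of $\cX$ is a product, so $\|\eta\|^2\le C\|\eta\|_\op$ if $\eta$ is a difference of probability measures.

\begin{proposition}\label{pro1}
Let $(t,\mu,\nu)\in\cO$. There is $c>0$ such that, for all marginals close to $(\mu,\nu)$, every coupling $\pi$ with bounded density satisfies
\begin{align}\label{gap}
\cE(\pi)\le e-c\|\pi-\pi^*\|_\op^2.
\end{align}
\end{proposition}

We first need two lemmas on measures $\mu=\sum\mu_i\delta_{x_i}$ and $\nu=\sum\nu_j\delta_{y_j}$ with finitely many atoms, at least two each. In these lemmas $t\ge0$ is arbitrary. We identify a coupling with the matrix $M=(\sqrt{\pi_{ij}})$, with rows $M_i$, and put
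\begin{align*}
\cE_v(\pi)=t\sum_{i,j}v(x_i)y_j\pi_{ij}+\sum_{i<i'}\frac{v(x_i)-v(x_{i'})}{x_i-x_{i'}}\big((M_i\cdot M_{i'})^2-\mu_i\mu_{i'}\big).
\end{align*}
This is linear in $v$, and equals $\cE$ for $v(x)=x$.

\begin{lemma}\label{lem2}
Every maximizer of $\cE$ maximizes $\cE_v$ for all nondecreasing $v$.
\end{lemma}
\begin{proof}
Let the $a_k,b_k$ take the values $x_i,y_j$ with frequencies tending to $\mu_i,\nu_j$, and let
\begin{align*}
\sH^v=t\sum_kv(a_k)b_{\sigma(k)}+\frac1N\sum_{a_k<a_l}\frac{v(a_k)-v(a_l)}{a_k-a_l}(s_{kl}-1).
\end{align*}
For distinct $a_k$, the Gaudin operators $tb_{\sigma(k)}+\frac1N\sum_{l\ne k}(s_{kl}-1)/(a_k-a_l)$ commute. Take linear combinations with coefficients constant on clusters of the $a_k$, and let each cluster collapse. This shows that the $\sH^v$ commute. For $v(x)=x$ the matrix is irreducible. Its Perron--Frobenius vector is then a positive eigenvector of every $\sH^v$, hence a top eigenvector when $v$ is nondecreasing. So the top eigenvalue is additive on the cone of nondecreasing $v$.

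Let $n_{ij}=N\pi_\sigma(\{(x_i,y_j)\})$ and $u=\prod\sqrt{n_{ij}!}$. A transposition between cells $(i,j)$ and $(i',j')$ with $i\ne i'$, $j\ne j'$ multiplies $u^2$ by $(n_{ij'}+1)(n_{i'j}+1)/(n_{ij}n_{i'j'})$. The other transpositions leave $u$ unchanged. Therefore
\begin{align}\label{Hu}
\sH^vu/u=N\cE_v(\pi_\sigma)+O(\sqrt N),\qquad\sH_tu/u=N\cE(\pi_\sigma)+O(\sqrt N).
\end{align}
By \eqref{barta} the top eigenvalue of $\sH^v$ is at most $N\max\cE_v+o(N)$. For the converse, take in \eqref{barta} a Lipschitz bump $g(\pi_\sigma)$ around a maximizer. Since $u^2$ gives the same mass to all tables $(n_{ij})$, we have $\|gu\|_2\ge c\|u\|_2$, while the last term of \eqref{barta} is $O(1/N)\|u\|_2^2$.

Thus $\max\cE_v$ is additive on the cone. To conclude, write $x=\epsilon v+(x-\epsilon v)$ with $\epsilon>0$ small.
\end{proof}

Let $\mathsf A=\mathrm{diag}(x_i)$ and $\mathsf B=\mathrm{diag}(y_j)$. For $\xi>a_+$ let $\lambda_M(\xi)$ be the top eigenvalue of
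\begin{align*}
L_M(\xi)=t\mathsf B+M^T(\xi-\mathsf A)^{-1}M.
\end{align*}
Fix $a_+<\xi_0<\xi_1$. A coupling is \emph{special} if it maximizes each of $\cE$, $\lambda_M(\xi_1)$ and $\int_{\xi_0}^{\xi_1}\lambda_M$ among all couplings.

\begin{lemma}\label{lem3}
(a) A special coupling exists.

(b) Let $t>0$ and let $M$ be special with positive entries. Then $M_{ij}^2=\mu_i\nu_j\rho(x_i,y_j)$ for some Liouville density $\rho$ on the rectangle spanned by the atoms. If $\tilde M$ is special and $\lambda_{\tilde M}=\lambda_M$ on $[\xi_0,\xi_1]$, then $\tilde M=M$.
\end{lemma}
\begin{proof}
(a) Add to $\mu$ atoms of mass $\epsilon$ at equally spaced points $\xi_0=\xi^1<\dots<\xi^d=\xi_1$, and rescale the old masses. The new rows of a coupling are $\sqrt\epsilon\,w_k$, with $w_k\ge0$ of norm one. Up to a constant and an error $O(\epsilon)$, $\epsilon^{-1}\cE_v$ equals $\sum_kw_k\cdot L_M(\xi^k)w_k$ for $v=1_{[\xi_0,\infty)}$, and $w_d\cdot L_M(\xi_1)w_d$ for $v=1_{[\xi_1,\infty)}$. As $\epsilon\to0$, the admissible set of $(M,w_1,\dots,w_d)$ converges to the product of the set of couplings of $\mu,\nu$ with the sets of nonnegative unit vectors. The top eigenvector of $L_M$ can be taken nonnegative. Apply Lemma \ref{lem2}, let $\epsilon\to0$, and then let $d\to\infty$.

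(b) First let $M$ be any special coupling. The matrix $L_M$ splits into irreducible blocks, one for each connected component of the bipartite graph of $M$. Their top eigenvalues are analytic in $\xi$. Choose a component, with rows $S$ and columns $S'$, whose eigenvalue is $\lambda_M$ on a left neighborhood of $\xi_1$. Let $w$ be its positive unit eigenvector at $\xi_1$, and $u=(\xi_1-\mathsf A)^{-1}Mw$. For every coupling $M'$,
\begin{align*}
\lambda_{M'}(\xi_1)\ge t\,w\cdot\mathsf Bw+2u\cdot M'w-u\cdot(\xi_1-\mathsf A)u,
\end{align*}
with equality at $M'=M$. So $M$ maximizes $\sum u_iw_j\sqrt{\pi_{ij}}$. Mixing with $\mu\otimes\nu$ shows that $M>0$ on $S\times S'$. Lagrange multipliers then give $M_{ij}=u_iw_j/(P_i+Q_j)$ on $S\times S'$. Define
\begin{align*}
\mathsf X(\zeta)=\xi_1-\sum_{j\in S'}\frac{w_j^2}{\zeta+Q_j},\qquad\mathsf Y(\zeta)=\lambda_M(\xi_1)+\sum_{i\in S}\frac{u_i^2}{\zeta-P_i}.
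\end{align*}
The equations for $u$ and $w$ say that $\mathsf X(P_i)=x_i$ and $\mathsf Y(-Q_j)=ty_j$. By partial fractions, the vectors $u^\zeta=(u_i/(\zeta-P_i))$ and $w^\zeta=(w_j/(\zeta+Q_j))$ satisfy
\begin{align*}
Mw^\zeta=(\mathsf X(\zeta)-\mathsf A)u^\zeta,\qquad M^Tu^\zeta=(\mathsf Y(\zeta)-t\mathsf B)w^\zeta.
\end{align*}
They are positive for large $\zeta$, so $\lambda_M(\mathsf X(\zeta))=\mathsf Y(\zeta)$ there. The map $(\mathsf X,\mathsf Y)$ is birational onto its image, because the poles of $\mathsf Y$ are simple and $\mathsf X$ separates them.

Now let $M>0$. On the rectangle spanned by the atoms, define increasing functions $P,Q$ by $\mathsf X(P(x))=x$ and $\mathsf Y(-Q(y))=ty$, with $P(x_i)=P_i$ and $Q(y_j)=Q_j$. The row and column sums of $\pi$ give $\mu_iP'(x_i)=u_i^2$ and $\nu_jQ'(y_j)=tw_j^2$. Hence $\rho=P'Q'/(t(P+Q)^2)$ is the required density.

Finally, the pairs $(\mathsf X,\mathsf Y)$ of $M$ and $\tilde M$ parametrize the same irreducible curve. So they differ by a M\"obius map fixing $\infty$, say $\zeta\mapsto\gamma\zeta+\gamma'$. Comparing poles and residues, we see that the component of $\tilde M$ contains all rows and columns, and that $u_i^2$, $w_j^2$, $P_i+Q_j$ are all multiplied by $\gamma$. Thus $\tilde M=M$.
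\end{proof}

\begin{proof}[Proof of Proposition \ref{pro1}]
For $t=0$, $-\cE$ is a multiple of the squared Hellinger distance between $\pi\otimes\pi$ and its image under the exchange of $y$ and $y'$. The $z$-marginals of these measures are $\pi$ and $\mu\otimes\nu$, which gives \eqref{gap}. For $t>0$ it is enough, by discretization, to treat finitely supported marginals with a uniform $c$.

Move the atoms $y_j$ to $y_j+\epsilon w(y_j)$, where $\|w\|_{H^2}\le1$. This adds $t\epsilon\la\pi,v\otimes w\ra$ to $\cE_v$. By Lemma \ref{lem1}, it changes the matrix of $\pi^*$ by $O(\epsilon)$ in $\ell^1$, uniformly in the atoms. Suppose that $\pi^*$ maximizes $\cE$ both before and after the move. Then Lemma \ref{lem2} gives, for $0\le v'\le1$ and every coupling $\pi$,
\begin{align}\label{HF}
e-\cE(\pi)\ge\cE_v(\pi^*)-\cE_v(\pi)\ge t\epsilon\la\pi-\pi^*,v\otimes w\ra-Ct\epsilon^2.
\end{align}
Every $v$ in the unit ball of $H^2$ is a bounded multiple of a difference of two such functions. Optimizing in $\epsilon$ gives \eqref{gap}. So it remains to prove that $\pi^*$ is a maximizer at all finitely supported points of $\cO$.

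Let $\theta=(t,(y_j))$ range over the product of $[0,t_1]$ and a small open ball, contained in $\cO$. Let $\mathcal U$ be the set of $\theta$ for which $\pi^*$ is the unique maximizer. It contains $\{t=0\}$. By connectedness, it suffices to show that each $\theta\in\overline{\mathcal U}$ is interior to $\mathcal U$.

Let $\theta_k\to\theta$, let $M^k$ be special at $\theta_k$, and suppose $M^k\to M$. Then $M$ is special at $\theta$. We claim that $M$ is the matrix $M^*$ of $\pi^*$. This is clear if $t=0$. On $\mathcal U$, Lemma \ref{lem3}(a) with arbitrary $\xi_1$ shows that $M^*$ maximizes $\lambda_M(\xi)$ for every $\xi>a_+$. This persists at $\theta$. Hence $\lambda_M\le\lambda_{M^*}$ on $[\xi_0,\xi_1]$, with equal integrals, and the claim follows from Lemma \ref{lem3}(b).

For large $k$, $M^k$ is therefore positive and comes from a Liouville density $\rho^k$. Take a pair of atoms as base point in \eqref{pq}. The numbers $p'(x_i)$, $q'(y_j)$ and $1-tp(x_i)q(y_j)$ are continuous functions of the matrix. By \eqref{XX}, so are $p(x_i)$, $q(y_j)$, $X$ and $\tilde X$. Thus $\rho^k$ extends to $\cR$ and converges to $\rho_t$. By local uniqueness, $M^k=M^*(\theta_k)$ for large $k$. So $\pi^*$ is a maximizer in a neighborhood of $\theta$. Letting $\epsilon\to0^\pm$ in \eqref{HF} shows that it is the only one.
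\end{proof}

\section{Approximate Solution}\label{sec4}
In this section and the next, $\mu_N\to\mu$, $\nu_N\to\nu$ and $t\le t_1<t_c(\mu,\nu)$. We write $\pi_t^*$ for the coupling $\pi^*$ of the limits.

\subsection{The Hamilton--Jacobi Equation}
Let $V$ be an analytic vector field with values in $\cV^*$. A zero of $V$ is \emph{attracting} if the derivative of $V$ there, restricted to $\cV^*$, generates an exponentially decaying semigroup. Such a zero $\pi_\infty$ depends analytically on the marginals and on any parameter of $V$. For every analytic $R$ we can then solve, near $\pi_\infty$,
\begin{align}\label{transport}
\la V,\nabla G\ra=R(\pi_\infty)-R,\qquad\text{by}\quad G(\pi)=\int_0^\infty\big(R(\pi_s)-R(\pi_\infty)\big)ds,
\end{align}
where $\pi_s$ is the flow of $V$ from $\pi$. The integral converges uniformly in a complex neighborhood, so $G$ is analytic.

Let $\rho\in\cX$ be any positive function satisfying the marginal conditions in \eqref{liou}. Put $\pi=\rho\,\mu\otimes\nu$, $\phi=\frac12\log\rho$ and $r=e^{\Delta\phi}$. Let $\cW$ be the orthogonal complement of $\cG$ in $L^2(\pi)$. The natural map $\iota:\cV\to\cW$ is compact, and $\iota^*w=w\pi$. Define
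\begin{align*}
\Lambda u=-\int r(\cdot,z')\Delta u(\cdot,z')\pi(dz'),\qquad\cB\eta=\int r(\cdot,z')\eta(dz').
\end{align*}
The operator $\Lambda$ acts on $\cV$ and on $\cW$, with $\iota\Lambda=\Lambda\iota$, and $\cB$ maps $\cV^*$ to $\cV$. The quadratic part of $\cH(\pi+\eta,\phi+u)$ is
\begin{align}\label{quad}
\tfrac12\la\eta,\cB\eta\ra-\la\eta,\Lambda u\ra+\la\iota^*\Lambda\iota u,u\ra.
\end{align}
The next lemma is proved in Appendix \ref{appB}. An operator is \emph{coercive} if it is self-adjoint and at least $c>0$.

\begin{lemma}\label{lem4}
$\Lambda$ is coercive on $\cW$. Let $K:\cV^*\to\cV$ be bounded and symmetric, with $1-2\iota K\iota^*$ coercive. Then $\cM=\Lambda-2K\iota^*\Lambda\iota$ satisfies $\|e^{-s\cM}\|_{\cV\to\cV}\le Ce^{-cs}$.
\end{lemma}
By \eqref{quad}, $-\cM^*$ is the derivative of $\partial_\phi\cH(\pi+\eta,\phi+K\eta)$ at $\eta=0$.

\begin{proposition}\label{pro2}
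Near the curve $\{(t,\pi_t^*):0\le t\le t_1\}$ there is an analytic function $\Phi_0(t,\pi)$ with $\cH(\pi,\nabla\Phi_0)=e$, where $e$ is evaluated at the marginals of $\pi$. Moreover:

(a) $\pi^*$ is an attracting zero of $V=\partial_\phi\cH(\pi,\nabla\Phi_0)$;

(b) $\Phi_0(0,\cdot)=0$, and $\partial_t\Phi_0=0$ at $(t,\pi_t^*)$;

(c) $2\Phi_0-\cD\le-c\|\pi-\pi_t^*\|^2$ near $\pi_t^*$, with equality at $\pi_t^*$, uniformly in $t$.
\end{proposition}
\begin{proof}
Take $\rho=\rho_t$ and let $\cB_0=\iota\cB\iota^*$. By \eqref{quad}, for $w\in\iota\cV$,
\begin{align*}
\cE((1+\epsilon w)\pi^*)=e-\frac{\epsilon^2}4\int w\,(\Lambda-2\cB_0)w\,d\pi^*+O(\epsilon^3).
\end{align*}
By \eqref{gap} and density, $\Lambda-2\cB_0$ is positive definite on $\cW$. It is a compact perturbation of $\Lambda$, so it is coercive. Therefore
\begin{align*}
Z=\Lambda^{-1/2}\big(\Lambda^{1/2}(\Lambda-2\cB_0)\Lambda^{1/2}\big)^{1/2}\Lambda^{-1/2}
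\end{align*}
is coercive and $Z\Lambda Z=\Lambda-2\cB_0$. Equivalently, $K_0=(1-Z)/2$ solves $\Lambda K_0+K_0\Lambda Z=\cB_0$.

We lift $K_0$ to $\cV$. If $e^{-sS}$ and $e^{-sS'}$ decay exponentially, the equation $SY+YS'=R$ has the unique solution $\int_0^\infty e^{-sS}Re^{-sS'}ds$. Using Lemma \ref{lem4} with $K=0$, define $K_1:\cW\to\cV$ and the symmetric $K:\cV^*\to\cV$ by
\begin{align*}
\Lambda K_1+K_1\Lambda Z=\cB\iota^*,\qquad\Lambda K+K\Lambda^*=\cB+2K_1\Lambda K_1^*.
\end{align*}
Uniqueness gives first $\iota K_1=K_0$ and then $K\iota^*=K_1$. In particular $1-2\iota K\iota^*=Z$. In the variables $\eta$ and $\tilde u=u-K\eta$, the linearization of \eqref{ham} at $(\pi^*,\phi^*)$ becomes
\begin{align*}
\dot\eta=-\cM^*\eta+2\iota^*\Lambda\iota\tilde u,\qquad\dot{\tilde u}=\cM\tilde u.
\end{align*}
By Lemma \ref{lem4} the equilibrium is hyperbolic in $\cV^*\times\cV$, with stable space $u=K\eta$. By the stable manifold theorem, its local stable manifold is a graph over $\eta$, analytic also in $t$ and in the marginals. The symplectic form is invariant and tangent vectors decay, so the form vanishes on this graph. Hence the graph is that of a gradient, on which $\cH=e$. We choose the primitive
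\begin{align*}
\Phi_0=\la\pi,\phi^*\ra+\tfrac12\la\eta,K\eta\ra+O(\|\eta\|^3),\qquad\eta=\pi-\pi^*.
\end{align*}
By uniqueness these local constructions agree along the curve. This gives (a). For $t=0$ the stable manifold is $\phi=0$. Also $\la\pi^*,\partial_t\phi^*\ra=0$ because $\pi_t^*$ has mass one. This gives (b).

For (c), identify $\cV^*$ with $\cV$ and let $Q=\iota^*\iota+\epsilon$. Since $2\iota K\iota^*\le1-c$, we have $2Q^{1/2}KQ^{1/2}\le1-c/2$ for small $\epsilon>0$. Test the variational formula for relative entropy with the representative of $Q^{-1}\eta$ which is orthogonal to $\cG$ in $L^2(\pi^*)$. This gives
\begin{align*}
\cD(\pi)-2\la\pi,\phi^*\ra=\int\log\frac{d\pi}{d\pi^*}\,d\pi\ge\tfrac12\la\eta,Q^{-1}\eta\ra-C\|\eta\|^3\ge\la\eta,K\eta\ra+c'\|\eta\|^2
\end{align*}
for small $\eta$. All the operators are norm continuous in $t$, so the constants are uniform.
\end{proof}

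\subsection{Approximation in $\ell^2$}
Fix a large $n$. We look for analytic functions $\Phi_k(t,\pi)$ and $e_k(t,\mu,\nu)$, with $e_0=e$, such that
\begin{align*}
\Phi=\sum_{k=0}^nN^{-k}\Phi_k,\qquad\gamma_N(t)=\sum_{k=0}^nN^{-k}e_k(t,\mu_N,\nu_N),\qquad\hat\sH_t=\sH_t-N\gamma_N(t)
\end{align*}
satisfy, near $\pi_t^*$,
\begin{align}\label{wkb}
\frac t{\alpha N}\partial_te^{N\Phi}=\big(\hat\sH_t+O(N^{-n})\big)e^{N\Phi}.
\end{align}
By Remark \ref{loss}, the condition of order $k\ge1$ is $\la V,\nabla\Phi_k\ra=e_k-R_k$, where $R_k$ is analytic and is determined by $\Phi_0,\dots,\Phi_{k-1}$. We solve it by \eqref{transport}. By induction, all $\Phi_k$ and $e_k$ vanish at $t=0$. So we can define
\begin{align}\label{hatE}
\hat E_t=E_t\exp\Big\{-\alpha N^2\int_0^t\gamma_N(s)\frac{ds}s\Big\},
\end{align}
which solves \eqref{FK} with $\hat\sH_t$ in place of $\sH_t$.

Fix $\delta>0$ so small that the above holds for the probability measures within $5\delta$ of $\pi_t^*$, and that the flow of $V$ takes this ball to the equilibrium. Let $\chi\in[0,1]$ be a smooth function of $\|\pi-\pi_t^*\|$, equal to $1$ up to $3\delta$ and to $0$ beyond $4\delta$. Put
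\begin{align*}
\Psi_t=e^{N(\chi\Phi-1+\chi)},\qquad\Theta_t=\chi\Phi_0-1+\chi,\qquad\cN_t=\{\|\pi-\pi_t^*\|<\delta\}.
\end{align*}
By Proposition \ref{pro2}(c), there is $c_0>0$ such that
\begin{align}\label{out}
\Theta_t-\tfrac12\cD\le-3c_0\quad\text{outside }\cN_t,\qquad0\le t\le t_1.
\end{align}

\begin{proposition}\label{pro3}
For large $N$ and $N^{-n}\le t\le t_1$, we have $|\hat E_t-\Psi_t|\le CN^{2-n}\Psi_t+f_t$ with $\|f_t\|_2\le e^{-c_0N}$.
\end{proposition}
\begin{proof}
We first bound the top eigenvalue of $\hat\sH_t$. Let $0<\delta'<\delta$. Round the $a_i,b_i$ to a fixed fine grid, which changes $\sH_t$ by at most $CN$ times the mesh. Then \eqref{barta}, \eqref{Hu} and \eqref{gap} show that, for large $N$,
\begin{align*}
(f,\hat\sH_tf)\le-cN\|f\|_2^2\qquad\text{if $f$ is supported in }\{\|\pi-\pi_t^*\|\ge\delta'\}.
\end{align*}
The bound at one $t$ implies it at nearby $t$, so it is uniform on $[0,t_1]$. On $\{\|\pi-\pi_t^*\|\le2\delta'\}$, \eqref{wkb} and Proposition \ref{pro2}(b) give $\hat\sH_t\Psi_t/\Psi_t\le Ct\delta'+C/N$. By \eqref{barta}, this bounds the form on functions supported there.

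Take Lipschitz functions $\chi_1(\pi),\chi_2(\pi)$ supported in these two sets, with $\chi_1^2+\chi_2^2=1$. A transposition changes them by $O(1/N)$. Hence $(f,\hat\sH_tf)$ differs from $\sum_i(\chi_if,\hat\sH_t\chi_if)$ by $O(1/N)\|f\|_2^2$, and
\begin{align*}
\hat\sH_t\le Ct\delta'+C_{\delta'}/N.
\end{align*}
Between any two times in $[N^{-n},t_1]$, the propagator of $\frac t{\alpha N}\partial_t-\hat\sH_t$ therefore has norm at most $\exp\{C\delta'N+C_{\delta'}\log N\}$ on $\ell^2$. As $\delta'$ is arbitrary, this norm is $e^{o(N)}$.

By \eqref{wkb}, $\frac t{\alpha N}\partial_t\Psi_t=(\hat\sH_t+\epsilon_1+\epsilon_2)\Psi_t$, where $\epsilon_1=O(N^{-n})$, and $\epsilon_2=O(N)$ vanishes on $\cN_t$. Let $\tilde E_t$ solve this equation without $\epsilon_2$, starting at $t=N^{-n}$ from $\Psi_t$ on $\cN_t$ and from $1$ elsewhere. At that time $\hat E_t$ and $\tilde E_t$ are both $1+O(N^{2-n})$. The maximum principle gives $\hat E_t=(1+O(N^{2-n}))\tilde E_t$ at all later times. By \eqref{out} and the large deviation upper bound, $\|\Psi_t1_{\cN_t^c}\|_2\le e^{-2c_0N}$. Duhamel's formula now gives $\|\tilde E_t-\Psi_t\|_2\le e^{-2c_0N+o(N)}$.
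\end{proof}

\section{Higher Order Expansion}\label{sec5}
Proposition \ref{pro3} does not yet determine $I_N$, since $(1,\Psi_t)$ may be much smaller than $(1,f_t)$. We apply it at the earlier coupling $te^{-T/(\alpha N)}$, with $T$ large and fixed, and study the remaining evolution directly. In this section $t<t_1$ is fixed, $\sH=\sH_t$ and $\Theta=\Theta_t$.

\subsection{The Dominant Trajectory}
A \emph{trajectory} is a solution of \eqref{ham} with $\pi_s\in\cP$. Its \emph{action} is $\mathcal A=\int(\cH-\la\dot\pi_s,\phi_s\ra)ds$. The following is proved in Appendix \ref{appC}.

\begin{lemma}\label{lem5}
For every continuous $G$ on $\cP$ there is a continuous $S_TG$ such that $\frac1N\log(e^{T\sH}e^{NG})=S_TG+o(1)$, uniformly in $\sigma$ and for bounded $T$.

(a) Every trajectory on $[0,T]$ satisfies $S_TG(\pi_0)\ge G(\pi_T)+\mathcal A$.

(b) Let $G$ be smooth, with derivatives bounded on bounded sets. The trajectories with $\phi_T=\nabla G(\pi_T)$ form a compact set. Call one of them \emph{optimal} if equality holds in (a). An optimal trajectory starts from every point of $\cP$, and each one satisfies
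\begin{align}\label{para}
S_TG(\pi)\ge S_TG(\pi_0)+\la\pi-\pi_0,\phi_0\ra-C\|\pi-\pi_0\|^2,\qquad\pi\in\cP.
\end{align}
These statements are uniform for bounded $T$. If $G=0$, then $\phi_0$ is $C'T$-Lipschitz on $\cR$, with $C'$ independent of $T$.
\end{lemma}
The $S_T$ form a semigroup, so by (a) the tail of an optimal trajectory is optimal. By \eqref{ldp} and the symmetry of $\sH$,
\begin{align}
\Gamma_T&:=\lim\tfrac1N\log\|e^{T\sH}1\|_2=\max\big(S_T0-\tfrac12\cD\big),\notag\\
\Gamma_T'&:=\lim\tfrac1N\log(1,e^{T\sH}e^{N\Theta})=\max\big(S_s0+S_{T-s}\Theta-\cD\big),\qquad0\le s\le T.\label{value}
\end{align}
We will twice use the following consequence of \eqref{para}. If $\pi_0$ maximizes $\kappa S_TG-\cD$ with $\kappa>0$, then by convexity of $\cD$ it also maximizes $\kappa\la\cdot,\phi_0\ra-\cD$. So it is given by \eqref{sink} with $\phi=\kappa\phi_0$.

\begin{lemma}\label{lem6}
For $T$ large enough, $\Gamma_T'>\Gamma_T-c_0/2$.
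\end{lemma}
\begin{proof}
Let $\pi$ be a maximizer for $\Gamma_T$. Then $\Gamma_T'\ge\Gamma_T+\Theta(\pi)-\frac12\cD(\pi)$. Since $\Theta=\frac12\cD$ at $\pi^*$, it suffices to show that the density $D=d\pi/d\pi^*$ satisfies $\int D\log D\,d\pi^*\to0$ as $T\to\infty$.

Take an optimal trajectory for $G=0$ from $\pi$. As just noted, $\pi$ has density $e^{2\phi_0+f+g}$. Hence $\cE(\pi)=\cH(\pi,\phi_0)$, and $\log D$ is $CT$-Lipschitz. Applying \eqref{para} to the tail after time $\tau$, we get
\begin{align*}
S_{T-\tau}0(\pi)\ge S_T0(\pi)-\tau\cE(\pi)-O(\tau^2).
\end{align*}
So $\cE(\pi)$ is at least the left derivative of $\Gamma$ at $T$. The function $\Gamma$ is convex and $\Gamma_0=0$. Lemma \ref{lem5}(a) at the equilibrium gives $\Gamma_T\ge Te-C$. Therefore $\cE(\pi)\ge e-C/T$, and by \eqref{gap} the difference $\eta=\pi-\pi^*$ has norm at most $CT^{-1/4}$.

Since $\cH(\pi,\phi^*)=e+\frac12\la\eta,\cB\eta\ra$, we obtain
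\begin{align*}
\frac14\iint r\Big(\sqrt{D(z)D(z')}-\sqrt{D(x,y')D(x',y)}\Big)^2d\pi^*d\pi^*=\cH(\pi,\phi^*)-\cE(\pi)\le CT^{-1/2}.
\end{align*}
By Cauchy--Schwarz, $D(z)D(z')-D(x,y')D(x',y)$ is $O(T^{-1/4})$ in $L^1$. Multiply it by $\rho(x,y')\rho(x',y)$ and integrate in $z'$ against $\mu\otimes\nu$. The first term gives $D(z)(1+O(\|\eta\|))$. The second gives $1$, because $\pi$ is a coupling. Thus $\|D-1\|_{L^1(\pi^*)}\le CT^{-1/4}$.

Cut $J'$ into $O(T)$ intervals $J_k$ of length at most $1/T$. The Lipschitz bound and the marginal condition give $D\le C/\nu(J_k)$ on $J\times J_k$. Hence $\int D^2d\pi^*=\int D\,d\pi\le CT$. The claim now follows from
\begin{equation*}
D\log D\le(1+2\log T)|D-1|+2T^{-2}(\log T)D^2.\qedhere
\end{equation*}
\end{proof}

Fix such a $T$. A \emph{dominant} trajectory is an optimal trajectory for $G=\Theta$ which starts from a maximizer of $S_T\Theta-\cD$.

\begin{proposition}\label{pro4}
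There is exactly one dominant trajectory $(\pi_s,\phi_s)$, and $\pi_T\in\cN_t$. Near the curve $\{(s,\pi_s):0\le s\le T\}$, the method of characteristics gives an analytic solution of
\begin{align*}
-\partial_s\Xi_s=\cH(\pi,\nabla\Xi_s),\qquad\Xi_T=\Phi_0,
\end{align*}
with $\nabla\Xi_s(\pi_s)=\phi_s$, and it agrees there with $S_{T-s}\Theta$ on $\cP$. Moreover $\pi_0$ is an attracting zero of $\partial_\phi\cH(\pi,\frac12\nabla\Xi_0)$.
\end{proposition}
\begin{proof}
\emph{Step 1: the endpoints.} Consider a dominant trajectory. The measure $\pi_0$ has density $\rho^0=e^{\phi_0+f+g}$. So all the $\pi_s$ have densities bounded above and below.

Each $\pi_s$ attains the maximum in \eqref{value}. Otherwise we could add a small bump at $\pi_s$ to $G=S_{T-s}\Theta$ without changing $\max(S_s0+G-\cD)=\max(S_sG-\cD)$, contrary to Lemma \ref{lem5}(a). Taking $s=T$, we get $\pi_T\in\cN_t$ from \eqref{out} and Lemma \ref{lem6}. Thus $\phi_T=\nabla\Phi_0(\pi_T)$, and the trajectory, continued beyond $T$, converges to $(\pi^*,\phi^*)$ modulo $\cG$.

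\emph{Step 2: uniqueness.} For large $|\xi|,|\xi'|$ define, with $y_{k+1}=y_1$,
\begin{align*}
\cI(\pi,\phi)=\sum_{k\ge1}\frac1k\int\prod_{i=1}^k\frac{e^{\phi(x_i,y_{i+1})-\phi(x_i,y_i)}}{(\xi-x_i)(\xi'-ty_i)}\,\pi(dz_i).
\end{align*}
This is analytic and depends on $\phi$ only modulo $\cG$. We claim that \eqref{ham} conserves it. By density we may suppose that $\pi$ is supported on a finite grid. For the matrices $h=(e^{\phi_{ij}})$ and $\omega=(\pi_{ij}/h_{ij})$, the equations read
\begin{align*}
\dot h=h-t\mathsf Ah\mathsf B-h\omega^Th,\qquad\dot\omega=-\omega+t\mathsf A\omega\mathsf B+\omega h^T\omega.
\end{align*}
It follows that $L=t\mathsf B+\omega^T(\xi-\mathsf A)^{-1}h$ satisfies $\dot L=[\xi t\mathsf B+\omega^Th,L]$. Since $e^{-\cI}=\det(\xi'-L)/\det(\xi'-t\mathsf B)$, the claim follows.

If $\phi$ is the logarithm of the density of $\pi$, modulo $\cG$, then the integrals factorize and
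\begin{align}\label{factor}
e^{-\cI(\pi,\phi)}=1-\int\frac{\pi(dz)}{(\xi-x)(\xi'-ty)}.
\end{align}
By Step 1 this applies to $(\pi_0,\phi_0)$, and $\cI(\pi_0,\phi_0)=\cI(\pi^*,\phi^*)$. For $t>0$ this determines all the moments of $\pi_0$. For $t=0$ we have $\Phi_0=0$, so $\phi_s=0$ and $\pi_0=\mu\otimes\nu$. In both cases $\pi_0$ is unique. It determines $\phi_0$ modulo $\cG$ on $\Sigma=\mathrm{supp}\,\mu\times\mathrm{supp}\,\nu$. The equations \eqref{ham} restricted to $\Sigma$ are closed, so all the $\pi_s$ are determined. The terminal condition then determines $\phi_s$.

\emph{Step 3: absence of conjugate points.} Solve \eqref{ham} backward from $(\pi,\nabla\Phi_0(\pi))$ at time $T$, for $\pi$ near $\pi_T$. Consider the derivative at $\pi_T$ of the position at time $s$. It is an invertible operator plus a compact one, because $\partial_\phi^2\cH:\cX\to\cX^*$ factors through $C(\cR)$. Suppose that it is not invertible for some $s\in[0,T)$, and let $s_*$ be the largest such time. Then there is a nonzero solution $(\eta_s,u_s)$ of the linearized equations with $\eta_{s_*}=0$ and $u_T=\nabla^2\Phi_0\,\eta_T$.

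For $s>s_*$ the characteristics define $\Xi_s$ near $\pi_s$, and $u_s=\nabla^2\Xi_s\,\eta_s$. By Lemma \ref{lem5}(a) and \eqref{value},
\begin{align*}
\Xi_s\le S_{T-s}\Theta\le\Gamma_T'+\cD-S_s0
\end{align*}
on $\cP$ near $\pi_s$, with equality at $\pi_s$. By the linearized equation, $\eta_s$ has zero marginals and a density which is uniformly $O(s-s_*)$. Take second differences in the direction $\eta_s$, and use \eqref{para} for $S_s0$. This gives $\la\eta_s,u_s\ra\le C(s-s_*)^2$. On the other hand, at $s=s_*$,
\begin{align*}
\frac d{ds}\la\eta_s,u_s\ra=\frac12\iint e^{\Delta\phi_s}(\Delta u_s)^2d\pi_sd\pi_s.
\end{align*}
So $\Delta u_{s_*}=0$ on $\Sigma\times\Sigma$. The linearized equations are closed on $\Sigma$, hence $\eta_s=0$ for all $s$. The terminal condition gives $u_s=0$, a contradiction. Thus $\Xi_s$ exists for all $s\in[0,T]$.

\emph{Step 4: $\Xi_s=S_{T-s}\Theta$ near $\pi_s$.} Let $\gamma$ be any optimal trajectory on $[s,T]$ from $\pi_s$. Let $P$ be its paraboloid \eqref{para}, with $C$ enlarged so that $P<S_{T-s}\Theta$ away from $\pi_s$. By Lemma \ref{lem5}(a), $S_sP(\pi_0)\ge S_T\Theta(\pi_0)$. By (a) again, an optimal trajectory for $G=P$ on $[0,s]$ from $\pi_0$ must end at $\pi_s$. It arrives with momentum $\nabla P(\pi_s)$, so it joins $\gamma$ to form a dominant trajectory. By Step 2, $\gamma$ is the tail of our trajectory.

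By compactness, optimal trajectories which start near $(s,\pi_s)$ therefore end near $\pi_T$. By Step 3 they are characteristics of $\Xi$, which proves the claim.

\emph{Step 5: nondegeneracy.} Take $\rho=\rho^0$ and $K=\frac12\nabla^2\Xi_0(\pi_0)$ in Lemma \ref{lem4}. We must show that $Z=1-2\iota K\iota^*$ is coercive. For $t=0$, $K=0$. In general $Z\ge0$, since $\pi_0$ maximizes $\Xi_0-\cD$, and $1-Z$ is compact. So it suffices to show that $Z$ is injective.

If $Zw=0$, then $w=\iota u$ with $u=\nabla^2\Xi_0(w\pi_0)$. The vector $(w\pi_0,u)$ is tangent to the graph of $\nabla\Xi_0$ over the functionals with marginals $\mu,\nu$. The function $\cI$ is constant on this graph, because the graph flows into the equilibrium. The same vector is tangent to the curve $\big((1+\epsilon u)\pi_0,\log((1+\epsilon u)\rho^0)\big)$, with $u$ represented orthogonally to $\cG$. On this curve \eqref{factor} holds. Differentiating it, we find that all the moments of $w\pi_0$ vanish. Hence $w=0$.
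\end{proof}

\subsection{The Expansion}
\begin{proof}[Proof of (i) and (ii)]
Let $t_N\to t$ with $t_N\ge2N^{-n}$, and put $\tau_s=t_Ne^{-s/(\alpha N)}$. Let $W_s$ solve
\begin{align}\label{W}
-\partial_sW_s=\sH_{\tau_s}W_s\quad(0\le s\le T),\qquad W_T=\Psi_{\tau_T}.
\end{align}
By \eqref{FK}, $E_{\tau_s}$ solves the same equation. By Lemma \ref{lem5} and the maximum principle, $\frac1N\log W_s=S_{T-s}\Theta+o(1)$. In particular $(1,W_0)=e^{N\Gamma_T'+o(N)}$.

Apply Proposition \ref{pro3} at $\tau_T$, and propagate to $s=0$. By Cauchy--Schwarz, the error $f_{\tau_T}$ contributes at most $e^{N(\Gamma_T-c_0)+o(N)}$ in $\ell^1$. By Lemma \ref{lem6} this is exponentially smaller than $(1,W_0)$. So the probability measures proportional to $E_{t_N}$ and to $W_0$ differ by $O(N^{2-n})$ in total variation. By \eqref{hatE} we also get
\begin{align}\label{lead}
\log I_N=\alpha N^2\int_0^{t_N}e(s,\mu_N,\nu_N)\frac{ds}s+O(N).
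\end{align}

We now expand $W_0$. The solution $\Xi_s$ depends analytically on the coupling, since its characteristics do. We take it at the coupling $t_N$. By Remark \ref{loss}, solving linear transport equations along the characteristics gives analytic functions $\Xi_{k,s}(t_N,\pi)$ such that
\begin{align*}
\tilde W_s=\exp\Big\{N\Xi_s+\sum_{k=1}^nN^{1-k}\Xi_{k,s}\Big\}
\end{align*}
solves \eqref{W} in a fixed tube around $(\pi_s)$, with $\sH_{\tau_s}$ replaced by $\sH_{\tau_s}+O(N^{-n})$. By Proposition \ref{pro4}, $W_s/\tilde W_s=e^{o(N)}$ in the tube, and this ratio is $1$ at $s=T$.

Consider the Markov chain which performs the transposition $(ij)$ at rate $s_{ij}\tilde W_s/(N\tilde W_s)$, stopped when it leaves the tube of half the radius. Its empirical measure has drift $\partial_\phi\cH(\pi,\nabla\Xi_s)+O(1/N)$, and makes jumps of size $O(1/N)$ at total rate $O(N)$. The martingale part stays in a compact subset of $\cX^*$, so finitely many test functions control its norm up to any given $\epsilon$. By the exponential martingale inequality, it exceeds $2\epsilon$ with probability at most $e^{-cN}$. By Gronwall's lemma, a chain started close enough to $\pi_0$ is stopped before time $T$ with exponentially small probability. The Feynman--Kac formula for $W_s/\tilde W_s$ now gives
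\begin{align*}
W_0=\big(1+O(N^{-n})\big)\tilde W_0\quad\text{in a fixed ball around }\pi_0.
\end{align*}

Let $\mathbb E$ be the expectation for the measure proportional to $\tilde W_0$ on this ball. Since $\pi_0$ is the only maximizer of $S_T\Theta-\cD$, every ball around it carries all but an exponentially small part of the mass of $W_0$. So \eqref{der} equals $\mathbb E\la\pi,xy\ra+O(N^{2-n})$. The operator
\begin{align*}
\mathsf LG=\frac1N\sum_{i<j}\big(s_{ij}\tilde W_0/\tilde W_0\big)^{1/2}(s_{ij}G-G)
\end{align*}
is symmetric with respect to $\tilde W_0$. Multiplying $G$ by a cutoff, we see that $\mathbb E\,\mathsf LG$ is exponentially small for every bounded $G$. For analytic $G$, $\mathsf LG$ has an expansion in $1/N$ with leading term $\la\partial_\phi\cH(\pi,\frac12\nabla\Xi_0),\nabla G\ra$. By Proposition \ref{pro4}, we can use \eqref{transport} order by order. It gives analytic $G_k(t_N,\pi)$ and $d_k(t_N,\mu_N,\nu_N)$ with
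\begin{align*}
\mathsf L\sum_{k<n}N^{-k}G_k=\sum_{k<n}N^{-k}d_k-\la\pi,xy\ra+O(N^{-n})
\end{align*}
near $\pi_0$. Taking expectations, we obtain
\begin{align}\label{final}
\frac1{\alpha N^2}\partial_t\log I_N\Big|_{t_N}=\sum_{k<n}N^{-k}d_k(t_N,\mu_N,\nu_N)+O(N^{2-n}).
\end{align}

The $d_k$ were constructed from $(t,\mu,\nu)$ alone, and \eqref{final} holds along every sequence, or subsequence, converging to that point. By a diagonal argument it holds uniformly in a neighborhood of the point, for $t_N\ge2N^{-n}$. At finitely supported measures with rational masses, \eqref{final} determines $d_k$ for $k<n-2$. These measures are dense. So the $d_k$ do not depend on $n$, $m$ or the other choices, and they are analytic on $\cO$.

Now integrate \eqref{final} in $t$, and put $F_k=\int_0^td_k$. The interval $[0,2N^{-n}]$ contributes $O(N^{-n})$. Since $n$ is arbitrary, this proves (i). Part (ii) follows from \eqref{lead}.
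\end{proof}

\section{Critical Coupling and Special Cases}\label{sec6}
\begin{proof}[Proof of (iii)]
First let the marginals be finitely supported, with $t<t_c$, and let $v$ be nondecreasing. By Proposition \ref{pro1} and Lemma \ref{lem2}, $\pi^*$ maximizes both $\cE$ and $\cE_v$. Hence the derivative of $e$ along $x_i\mapsto x_i+\epsilon v(x_i)$ is $t\la\pi^*,v\otimes y\ra$, and this also equals $t\partial_t\max\cE_v$. Since $\max\cE_v=0$ at $t=0$, the derivative of $F_0$ in this direction is $\max\cE_v$. Differentiating in $y_j$, we get $\partial_{x_i}\partial_{y_j}F_0=t\mu_i\nu_j\rho_t(x_i,y_j)$.

Measures with atoms at prescribed points are dense. Therefore, on all of $\cO$,
\begin{align*}
\partial_\mu\partial_\nu F_0[\delta_{a_+}-\delta_{a_-},\delta_{b_+}-\delta_{b_-}]=t\iint_\cR\rho_t\,dx\,dy.
\end{align*}
This blows up at $t_c$ by Lemma \ref{lem1}(c).
\end{proof}

\begin{proof}[Proof of (iv)]
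In the first case the marginal condition gives $\iint\rho_t\,dx\,dy\le|J|/c$. In the second case it gives
\begin{align*}
2\iint\rho_t\,dx\,dy\le\iint\rho_t\Big(\frac{g(y)}{f(x)}+\frac{f(x)}{g(y)}\Big)dx\,dy\le\int_J\frac{dx}f+\int_{J'}\frac{dy}g.
\end{align*}
In both cases Lemma \ref{lem1}(c) gives $t_c=\infty$.
\end{proof}

\subsection{Low Rank Case}
Let $G_\nu(\xi)=\int\nu(dy)/(\xi-y)$, and let $G_\nu(b_\pm)$ be its limits from outside $J'$. Let $R_\nu(s)=G_\nu^{-1}(s)-1/s$.

\begin{corollary}\label{cor1}
Let $\beta>0$, $t>0$, $\nu_N\to\nu$ and $A_N=\mathrm{diag}(\theta_1,\dots,\theta_k,0,\dots,0)$. Suppose that all $t\theta_i$ lie in a fixed compact subset of $(G_\nu(b_-),G_\nu(b_+))$. Then there is $c>0$ such that \eqref{main} holds uniformly for $k\le cN$. For fixed $k$ and every $n$,
\begin{align*}
\exp\Big\{-\frac{\beta N}2\sum_{i=1}^k\int_0^{t\theta_i}R_{\nu_N}(s)ds\Big\}I_N^{(\beta)}=m_0+\frac{m_1}N+\dots+\frac{m_n}{N^n}+O\Big(\frac1{N^{n+1}}\Big),
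\end{align*}
where the $m_j$ are continuous functions of the $t\theta_i$ and of $\nu_N$, and $m_0>0$.
\end{corollary}
\begin{proof}
Let $\mu=\delta_0$, and take the base point $(0,y_0)$ with $y_0$ inside $J'$. Then $q(y)=y-y_0$ and $tX(\zeta)=G_\nu(y_0+1/(t\zeta))$. By Lemma \ref{lem1}(a), $t<t_c(\delta_0,\nu)$ if and only if $tJ\subset(G_\nu(b_-),G_\nu(b_+))$. The first claim follows because $\cO$ is open.

For fixed $k$, we have $\mu_N=\delta_0+\frac1N\sum_i(\delta_{\theta_i}-\delta_0)$. Take the Taylor expansion of each $F_j$ at $\delta_0$, where $F_j$ vanishes, and exponentiate. The term of order $N$ in $\log I_N$ is a sum of rank one limits, whose value is given in \cite{GuMa}.
\end{proof}
The normalization of \cite{Hu} is $t=2/\beta$. For $J'=[-M,M]$ we always have $|G_\nu(\pm M)|\ge1/(2M)$, and the set of all $\nu$ is compact. So if one only knows that $\|B_N\|\le M$, the expansion holds for $|\theta_i|<\beta/(4M)$.

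\subsection{Unitary Case}
\begin{corollary}
For $\beta=2$ we have $F_{2g+1}=0$ on $\cO$. The function $F_{2g}$ is the analytic continuation along $[0,t_c)$ of the generating series of genus $g$ monotone double Hurwitz numbers.
\end{corollary}
\begin{proof}
By \cite{GuNo,No}, for small $t$ the quantity $N^{-2}\log I_N^{(2)}$ has an expansion in powers of $N^{-2}$ whose coefficients are these series, evaluated at the moments of $\mu_N,\nu_N$. Compare it with \eqref{main} at finitely supported measures with rational masses. Then use density and analyticity in $t$.
\end{proof}

\appendix
\section{The Liouville Equation}\label{appA}
\begin{proof}[Proof of Lemma \ref{lem1}]
(a) Define $p'=\rho(\cdot,y_0)/\rho(x_0,y_0)$ and $q'=\rho(x_0,\cdot)$. On $\{tpq<1\}$ both sides of \eqref{pq} solve the Liouville equation, with the same values on the lines $x=x_0$ and $y=y_0$. They agree there by Gronwall's lemma. Since $\rho$ is bounded, this set is all of $\cR$. The marginal conditions read $(X\circ p)'=(\tilde X\circ q)'=1$. In particular $p,q$ are analytic, and uniform convergence of Liouville densities, together with convergence of $(t,\mu,\nu)$, implies convergence of all derivatives.

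(b) Take the base point $(a_-,b_-)$, and let $p_+=p(a_+)$, $q_+=q(b_+)$. Consider the equations
\begin{align*}
p'(x)\int\frac{q'\,d\nu}{(1-tp(x)q)^2}=1,\qquad q'(y)\int\frac{p'\,d\mu}{(1-tp\,q(y))^2}=\kappa,
\end{align*}
for $(p',q',\kappa)\in H^m(J)\times H^m(J')\times\mathbb R$ with $p'(a_-)=1$. Integration shows that they force $\kappa=1$. They are analytic in all variables. Their linearization is an isomorphism plus a compact operator. By the implicit function theorem it suffices to show that it is injective. This is clear for $t=0$.

Let $t>0$, and denote by a dot the variation along an element of the kernel. Again $\dot\kappa=0$. Put
\begin{align*}
Y(\zeta)=t\tilde X\Big(\frac1{t\zeta}\Big)=tb_-+\int\frac{p'\,d\mu}{\zeta-p},\qquad\Omega=\dot Y\,dX-\dot X\,dY.
\end{align*}
For $|\zeta|<1/(tq_+)$, the numbers $(1-t\zeta q)^{-2}$ with $0\le q\le q_+$ lie in an open half-plane through $0$. So $X'\ne0$, and $v=\dot X/X'$ is holomorphic in this disc. Varying $X(p(x))=x$ gives $\dot p=-v(p)$. Hence
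\begin{align*}
\dot Y-vY'=\int\frac{v(\zeta)-v(p)-v'(p)(\zeta-p)}{(\zeta-p)^2}\,p'\,d\mu.
\end{align*}
So $\Omega$ is holomorphic in the disc. The change of variable $\zeta\mapsto1/(t\zeta)$ exchanges the roles of $p$ and $q$ and changes the sign of $\Omega$. Therefore $\Omega$ and the vector field $(\dot Y/Y')\partial_\zeta$ are holomorphic on $\{|\zeta|>p_+\}\cup\{\infty\}$.

These two discs cover the sphere, so $\Omega=0$. Then $v\,\partial_\zeta=(\dot Y/Y')\partial_\zeta$ is a holomorphic vector field on the sphere. By the normalizations in \eqref{pq}, it has a double zero at $0$ and a zero at $\infty$. So it vanishes, and $\dot p=\dot q=0$.

(c) We have $t\iint\rho_t\,dx\,dy=-\log(1-tp_+q_+)$. Suppose that this stays bounded along a sequence $t\uparrow t_c$. Since $\int q'd\nu=1$, the first equation above bounds $p'$ from above and below, and the second then does the same for $q'$. By \eqref{XX} all higher derivatives are bounded. So a subsequence converges to a Liouville density at $t_c$. By (b) the family continues beyond $t_c$, a contradiction.
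\end{proof}

\section{Linear Stability}\label{appB}
\begin{proof}[Proof of Lemma \ref{lem4}]
The measure $r\,\pi\otimes\pi$ is invariant under $x\leftrightarrow x'$ and under $y\leftrightarrow y'$. So $\Lambda$ is self-adjoint on $L^2(\pi)$, with quadratic form $\frac14\iint r(\Delta u)^2d\pi d\pi$. Since $\rho$ is bounded above and below, this form is comparable to the squared distance from $u$ to $\cG$ in $L^2(\mu\otimes\nu)$. Thus $\Lambda$ is coercive on $\cW$.

Each class in $\cV$ has a unique representative with
\begin{align}\label{mean}
\int u\rho\,d\nu=0\text{ on }J,\qquad\int u\rho\,d\mu=0\text{ on }J'.
\end{align}
To find it, subtract the orthogonal projection $f+g$ in $L^2(\pi)$, and use \eqref{mean} to define $f,g$ on the whole intervals. By antisymmetry in $y,y'$, $\Lambda u$ always satisfies \eqref{mean}.

Let $u_s=e^{-s\Lambda}u_0$, where $u_0$ satisfies \eqref{mean} and has norm one in $\cX$. Write $\Lambda=d-\Pi_1-\Pi_2+\Pi_3$. Here $d=\int r\,\pi(dz')\ge c$, and $\Pi_1u$, $\Pi_2u$, $\Pi_3u$ are the integrals of $u(x,y')$, $u(x',y)$, $u(z')$ against $r\,\pi(dz')$. By coercivity, $u_s$ decays exponentially in $L^2(\pi)$. Hence $\Pi_2u_s$ and $\Pi_3u_s$ decay exponentially in $H^m(J;L^2(\nu))$.

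For fixed $x$, $\Pi_1-d$ generates a jump process on $J'$, reversible for $\rho(x,\cdot)\nu$. Its jump kernel is at least $c\nu$, so it has a spectral gap, uniformly in $x$. Differentiate the equation for $u_s$ and the first condition in \eqref{mean} $k$ times in $x$. Then $\partial_x^ku_s$ solves the equation of this process, and both its source and its mean are controlled by $\Pi_2u_s$, $\Pi_3u_s$ and the derivatives of lower order. By induction on $k\le m$, $u_s$ decays exponentially in $H^m(J;L^2(\nu))$. By symmetry it does so in $H^m(J';L^2(\mu))$.

These two norms control the three $\Pi_iu_s$ in $\cX$. Since $\|e^{-sd}\|_\cX\le Ce^{-cs}$, Duhamel's formula gives exponential decay in $\cX$. This is the case $K=0$.

In general, with $Z=1-2\iota K\iota^*$, we have $\iota\cM=Z\Lambda\iota$. The operator $Z\Lambda$ is similar to the coercive operator $Z^{1/2}\Lambda Z^{1/2}$. So $\iota e^{-s\cM}$ decays exponentially, and Duhamel's formula with respect to $e^{-s\Lambda}$ finishes the proof.
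\end{proof}

\section{Evolution over a Bounded Time}\label{appC}
\begin{proof}[Proof of Lemma \ref{lem5}]
\emph{A priori bounds.} Along a trajectory,
\begin{align*}
-\partial_s\partial_x\phi=ty+\int e^{\Delta\phi}\big(\partial_x\phi(x,y')-\partial_x\phi(x,y)\big)\pi_s(dz').
\end{align*}
By the maximum principle, $\|\partial_x\phi_s\|_\infty\le\|\partial_x\phi_T\|_\infty+C(T-s)$, and likewise for $\partial_y\phi_s$. So $\Delta\phi_s$ and $\phi_s$ are bounded. The function $h=e^\phi$ satisfies
\begin{align*}
-\dot h=(txy-1)h+\int h(x,y')h(x',y)h(z')^{-1}\pi_s(dz').
\end{align*}
Gronwall's lemma bounds first $\sup_y\|h(\cdot,y)\|_{H^m}$ and $\sup_x\|h(x,\cdot)\|_{H^m}$, and then $\|h\|_\cX$. So $\phi_s$ is bounded in $\cX$ in terms of $T$ and $\|\phi_T\|_\cX$. A trajectory with $\phi_T=\nabla G(\pi_T)$ is therefore a Lipschitz function of $\pi_T\in\cP$, which gives the compactness.

\emph{Lower bound.} Given a trajectory $\gamma$, put $\eta=\pi-\pi_s$ and
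\begin{align*}
P^\gamma_s(\pi)=\ell_s+\la\eta,\phi_s\ra-\kappa_s\|\eta\|^2,\qquad\dot\ell_s=\la\dot\pi_s,\phi_s\ra-\cH(\pi_s,\phi_s).
\end{align*}
For $\pi\in\cP$, $\cH(\pi,\cdot)$ is convex, so it lies above its tangent at $\phi_s$. By \eqref{ham} the terms of order zero and one in $\eta$ cancel, and we get
\begin{align*}
\partial_sP_s^\gamma+\cH(\pi,\nabla P_s^\gamma)\ge(-\dot\kappa_s-C-C\kappa_s)\|\eta\|^2.
\end{align*}
Choose $\kappa_T\ge0$ and $\dot\kappa_s=-C(1+\kappa_s)$. Then \eqref{symbol} and the maximum principle give
\begin{align}\label{sub}
e^{(T-s)\sH}e^{NP_T^\gamma}\ge e^{NP_s^\gamma-O(1)}.
\end{align}
If $G$ is continuous, $\ell_T<G(\pi_T)$ and $\kappa_T$ is large, then $P_T^\gamma\le G$. This proves (a) whenever the limit $S_TG$ exists.

\emph{Existence of optimal trajectories.} Let $G$ be smooth. For the trajectories with $\phi_T=\nabla G(\pi_T)$, take $\ell_T=G(\pi_T)$ and one $\kappa_T$ for which all $P_T^\gamma\le G$. We show that $S_{T-s}G$ exists and that an optimal trajectory on $[s,T]$ starts from every point. We use backward induction on $s$, in steps of length at most some fixed $\tau_0$.

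Suppose that this holds at $s$. By \eqref{sub}, $S_{T-s}G=\max_\gamma P_s^\gamma$, which contains \eqref{para}. Let $\tilde P^\gamma$ be $P_s^\gamma$ with $\kappa_s+1$ in place of $\kappa_s$. Then still $S_{T-s}G=\max_\gamma\tilde P^\gamma$, and $\tilde P^\gamma$ can touch $S_{T-s}G$ only at the starting point of $\gamma$.

The $\tilde P^\gamma$ form a compact family, with bounds independent of $s$. So for a time $\tau\le\tau_0$, the Hamilton--Jacobi equation with data $\tilde P^\gamma$ has a smooth solution near $\cP$, given by characteristics. By \eqref{symbol} and the maximum principle, this solution is $S_\tau\tilde P^\gamma$. Approximating the maximum over $\gamma$ by finite maxima, we see that $S_{T-s+\tau}G$ exists and equals $\max_\gamma S_\tau\tilde P^\gamma$.

Given $\pi$, choose a maximizing $\gamma$. The characteristic from $\pi$ is a trajectory, which ends at some $\pi'$ with momentum $\nabla\tilde P^\gamma(\pi')$. Applying (a) to it, we get $S_{T-s}G(\pi')\le\tilde P^\gamma(\pi')$. So $\pi'$ is the starting point of $\gamma$, the momenta agree there, and the two pieces form an optimal trajectory. This completes the induction.

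Finally, a continuous $G$ is a uniform limit of smooth ones, so $S_TG$ exists in that case as well.
\end{proof}

\end{document}
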